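\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\eps}{\varepsilon}

\title{The optimal vertex isoperimetric profile is attained by non-bipartite Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
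For every $\eps>0$ and every large $d$, we construct an explicit infinite family of $d$-regular Cayley graphs of finite simple groups in which every set $A$ of vertices has
\[(1\pm\eps)\left(1-e^{-d|A|/N}\right)N\]
neighbors, where $N$ is the number of vertices. At no density of $A$ can a large $d$-regular graph guarantee asymptotically more. It follows that the best outer vertex isoperimetric constant of large Cayley graphs of degree $d$ is $1-(2\log 2+o(1))/d$, the same as for arbitrary regular graphs. Both results come from a Poisson law for the number of neighbors that a vertex has in $A$, which holds for all sets $A$ at once. We also obtain biregular bipartite graphs with the optimal profile on both sides.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite simple $d$-regular graph on $N$ vertices, and let
\[t_1\leq t_2\leq\cdots\leq t_N=1\]
be the eigenvalues of its normalized adjacency matrix. For $A\subseteq V$, write $\Gamma(A)$ for the set of vertices with a neighbor in $A$. The \emph{vertex isoperimetric profile} of $G$ records the least value of $|\Gamma(A)|$ for each size of $A$. The \emph{outer vertex isoperimetric constant} is
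\[h_{out}=\min_{0<|A|\leq N/2}\frac{|\Gamma(A)\setminus A|}{|A|}.\]

Alon \cite{Alon} and Bobkov, Houdr\'e and Tetali \cite{BHT} bounded $t_{N-1}$ in terms of $h_{out}$. Breuillard, Green, Guralnick and Tao \cite{BGGT} found that, on a non-bipartite Cayley graph, $h_{out}$ controls $t_1$ as well. After quantitative work in \cite{Biswas,MRT}, Hu and Liu \cite{HL} proved that both $1+t_1$ and $1-t_{N-1}$ are at least a constant times $h_{out}^2/d$ on such a graph. For non-bipartite vertex transitive graphs the same holds, and the order of $d$ is now known to be sharp \cite{DHLZ}.

These estimates take the vertex isoperimetry of a Cayley graph as their input. We ask how good that input can be. Put $\lambda=d|A|/N$. A random set shows that, for large $d$ and $N$, no graph can guarantee more than
\begin{equation}\label{eq:benchmark}
|\Gamma(A)|\approx\left(1-e^{-\lambda}\right)N,
\end{equation}
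see Proposition \ref{prop:upper}. For random regular graphs, lower bounds are proved by a union bound over all sets, see \cite{HLW,KW}. This method does not apply directly to a Cayley graph, which is specified by $O(d\log N)$ bits once the group is given.

Eigenvalues do not reach (\ref{eq:benchmark}). On a Ramanujan graph, Tanner's inequality \cite{Tanner} gives
\[|\Gamma(A)|\geq\frac{\lambda}{\lambda+4}\,N.\]
Kahale \cite{Kahale} raised the resulting bound for small sets from about $d|A|/4$ to about $d|A|/2$, and showed that a nearly optimal spectrum implies no more. Kamber and Kaufman \cite{KK} found the same obstruction in number theoretic Ramanujan graphs.

Beyond the spectral method, most work concerns \emph{lossless expansion}, that is, the bound $|\Gamma(A)|\geq(1-\eps)d|A|$ for sets of sufficiently small density. Capalbo, Reingold, Vadhan and Wigderson \cite{CRVW} obtained it on one side of explicit bipartite graphs, see also \cite{CRT,Golowich}. Following \cite{HLMOZ}, Hsieh, Lubotzky, Mohanty, Reiner and Zhang \cite{HLMRZ} obtained it on both sides, for densities below a constant depending on $d$. Their graphs carry a free group action with many orbits. Becker \cite{Becker} constructed Cayley graphs with the weaker property of unique neighbor expansion.

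Lossless expansion describes only the slope of (\ref{eq:benchmark}) at $\lambda=0$. It does not address sets of size comparable to $N/d$, where the profile bends and where the extremal value of $h_{out}$ is decided. To our knowledge, no explicit family of bounded degree, with or without symmetry, has been shown to attain (\ref{eq:benchmark}) in that range. We prove that Cayley graphs attain the whole curve.

\begin{theorem}\label{thm:Main1}
For every $\eps>0$ and every sufficiently large $d$, there are an integer $n\geq3$ and a power $Q$ of $2$ with the following property. For every finite extension $\F$ of $\F_Q$, the group $X=\PSL_n(\F)$ has a $d$-regular Cayley graph in which every $A\subseteq X$ satisfies
\begin{equation}\label{eq:profile}
(1-\eps)\left(1-e^{-d|A|/N}\right)\leq\frac{|\Gamma(A)|}{N}\leq(1+\eps)\left(1-e^{-d|A|/N}\right),
\end{equation}
where $N=|X|$. Moreover, $t_1,\ldots,t_{N-1}$ lie in $[-\eps,\eps]$.
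\end{theorem}

The graphs are explicit: the neighbors of a vertex can be listed in time polynomial in $\log N$, see Remark \ref{rem:explicit}.

Let $h^*(d)$ be the upper limit of $h_{out}$ over $d$-regular graphs as $N\to\infty$, and let $h^*_{Cay}(d)$ be the same upper limit over non-bipartite Cayley graphs. The expander mixing lemma gives $h_{out}\geq1-(8+o(1))/d$ for non-bipartite Ramanujan graphs. Theorem \ref{thm:Main1} identifies the extremal constant. All logarithms are natural.

\begin{corollary}\label{cor:hout}
As $d\to\infty$, both $h^*(d)$ and $h^*_{Cay}(d)$ equal
\[1-\frac{2\log2+o(1)}{d}.\]
\end{corollary}

We deduce Theorem \ref{thm:Main1} from a finer statement, which says how many times each vertex is reached. Denote by $\Po(\lambda)$ the Poisson distribution of mean $\lambda$, and by $\dtv$ the total variation distance. A function on $X$ is viewed as a random variable under the uniform measure.

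\begin{theorem}\label{thm:Main2}
Let $v\geq1$ be an integer and $\eps>0$. For every sufficiently large multiple $d$ of $v$, there are $n\geq3$ and a power $Q$ of $2$ with the following property. For every finite extension $\F$ of $\F_Q$, the group $X=\PSL_n(\F)$ contains disjoint symmetric sets $S_1,\ldots,S_v\subseteq X\setminus\{1\}$ of size $d/v$ such that, for all $A_1,\ldots,A_v\subseteq X$, the function
\[D(x)=\sum_{i=1}^v|xS_i\cap A_i|\]
and its mean $\lambda$ satisfy
\begin{equation}\label{eq:poisson}
\dtv\left(D,\Po(\lambda)\right)\leq\eps\lambda.
\end{equation}
The nontrivial eigenvalues of the Cayley graph of $S_1\cup\cdots\cup S_v$ lie in $[-\eps,\eps]$.
\end{theorem}

Our generators are words $h^{-1}gh'$. The outer letters come from subgroups $H_1,\ldots,H_k$ with two competing properties. Any $r$ of them generate a group of bounded order. Hence the first $r$ moments of $D$ are sums over bounded pieces of the graph, and inside one piece a union bound over all sets is affordable. On the other hand, any $r+1$ of them generate $X$, and they do so robustly enough for an entropy inequality of Shearer type. This inequality spreads the edges leaving an arbitrary set evenly over the pieces. The middle letter ensures that almost all edges entering one piece use independent randomness, although the graph looks the same from every vertex.

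Several ingredients are borrowed. The shape of the words is that of the zig-zag product \cite{RVW,ALW}. The subgroups are modeled on the coset complexes of Kaufman and Oppenheim \cite{KO}, and we control them by the method of angles \cite{DJ,EJ,Kassabov}. Random graphs of constant size are placed on high dimensional complexes in \cite{CRT,Golowich,HLMOZ,HLMRZ}, and the last of these papers also uses a Loomis--Whitney inequality. Our operator estimates are variants of the Alon--Roichman theorem \cite{AR}.

The case $v>1$ of Theorem \ref{thm:Main2} leads to unbalanced graphs.

\begin{theorem}\label{thm:Main3}
Let $a,b\geq1$ be integers and $\eps>0$. For every sufficiently large $d_0$, there is an explicit infinite family of bipartite graphs, with degree $d_1=bd_0$ on one side $V_1$ and degree $d_2=ad_0$ on the other side $V_2$, such that
\[|\Gamma(A)|=(1\pm\eps)\left(1-e^{-d_i|A|/|V_j|}\right)|V_j|\]
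for all $A\subseteq V_i$ and $\{i,j\}=\{1,2\}$. A group acts freely on each graph, with $a$ orbits on $V_1$ and $b$ orbits on $V_2$.
\end{theorem}

All these results are asymptotic in $d$, and our error terms decay slowly. We do not obtain Ramanujan graphs, and we do not settle the question in \cite{HLMRZ} on edge expansion beyond the spectral bound.

Section \ref{sec:prelim} fixes notation and lists the results we quote. Section \ref{sec:shearer} proves the Shearer-type inequality, and Section \ref{sec:groups} builds the subgroups to which it is applied. Theorem \ref{thm:Main2} is proved in Section \ref{sec:poisson}. Theorem \ref{thm:Main1} and Corollary \ref{cor:hout} follow in Section \ref{sec:applications}, and Theorem \ref{thm:Main3} in Section \ref{sec:extensions}.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\ldots,n\}$. The symbol $\E$ denotes a uniform average, and $C$ an absolute constant that may change from line to line.

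\subsection{Cayley graphs and averaging operators}

Let $X$ be a finite group, and let $S\subseteq X\setminus\{1\}$ be symmetric, meaning that $S=S^{-1}$. The Cayley graph $C(X,S)$ joins $x$ to $xs$ for every $s\in S$. We put $\mu(A)=|A|/|X|$, and take all inner products and norms of functions with respect to $\mu$.

The right regular representation is $\pi(g)f(x)=f(xg)$. For a subgroup $H$, the operator
\[P_H=\E_{h\in H}\,\pi(h)\]
averages over the cosets $xH$. It is the orthogonal projection onto the $H$-invariant functions. It preserves means and does not increase $L^1$ norms.

\subsection{Upper bounds for vertex isoperimetry}

\begin{proposition}\label{prop:upper}
Fix $d$ and $\alpha\in(0,1)$, and let $N\to\infty$. Every $d$-regular graph on $N$ vertices has a set $A$ of size $\lfloor\alpha N\rfloor$ with
\[\frac{|\Gamma(A)|}{N}\leq\left(1+\frac1d\right)\left(1-e^{-d\alpha}\right)+o(1).\]
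It also satisfies $h_{out}\leq2^{d/(d+1)}-1+o(1)$.
\end{proposition}

\begin{proof}
For a random set of this size, $|\Gamma(A)|/N$ has expectation $1-(1-\alpha)^d+o(1)$. With $\lambda=d\alpha$ we have $e^{-\lambda}-(1-\alpha)^d\leq\lambda^2e^{-\lambda}/d\leq(1-e^{-\lambda})/d$, which gives the first claim.

In the same way, for $\beta<1-2^{-1/(d+1)}$ and large $N$, some set $B$ of size $\lfloor\beta N\rfloor$ has $|B\cup\Gamma(B)|\leq N/2$. Choose $A$ of size $\lfloor N/2\rfloor$ outside $B\cup\Gamma(B)$. Then $\Gamma(A)\setminus A$ avoids $A\cup B$, so $h_{out}\leq1-2\beta+o(1)$.
\end{proof}

\subsection{Concentration inequalities}

\begin{lemma}\label{lem:tropp}
Let $\Lambda$ be a subgroup of $X$. Let $T_1,\ldots,T_m$ be independent random operators, each a convex combination of the $\pi(g)$ with $g\in\Lambda$. The probability that $\frac1m\sum_iT_i$ differs from its expectation by more than $\tau$ in operator norm is at most $2|\Lambda|e^{-m\tau^2/32}$.
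\end{lemma}

\begin{proof}
The matrix Hoeffding inequality \cite[Theorem 1.3]{Tropp} says that a sum of $m$ independent centered Hermitian $s\times s$ matrices of norm at most $2$ has an eigenvalue above $m\tau$ with probability at most $se^{-m\tau^2/32}$. The restriction of $\pi$ to $\Lambda$ is a multiple of the regular representation of $\Lambda$. So we may work with $|\Lambda|\times|\Lambda|$ matrices and apply the inequality to their Hermitian dilations.
\end{proof}

\begin{lemma}[McDiarmid \cite{McDiarmid}]\label{lem:mcd}
Suppose that a function of $m$ independent random variables changes by at most $1$ when one variable is changed. Then it differs from its expectation by more than $\tau$ with probability at most $2e^{-2\tau^2/m}$.
\end{lemma}

\subsection{A character bound}

Gluck \cite{Gluck1,Gluck2} proved that $|\chi(y)|\leq CQ^{-1/2}\chi(1)$ for every nontrivial irreducible character $\chi$ and every noncentral element $y$ of $\SL_s(\F_Q)$, $s\geq3$. The average over the conjugacy class of $y$ acts on the corresponding representation as the scalar $\chi(y)/\chi(1)$. This gives the following form of his result.

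\begin{lemma}[Gluck]\label{lem:gluck}
Let $H\leq X$ be isomorphic to $\SL_s(\F_Q)$ with $s\geq3$, and let $y$ be a noncentral element of $H$. Then
\[\left\|\E_{g\in H}\,\pi(gyg^{-1})-P_H\right\|\leq CQ^{-1/2}.\]
\end{lemma}

\subsection{Poisson approximation}

\begin{lemma}\label{lem:moments}
Let $Z:X\to\{0,1,2,\ldots\}$ and $0\leq\lambda\leq c$. If $\left|\E\binom Zs-\lambda^s/s!\right|\leq\delta$ for $1\leq s\leq r$, then
\[\dtv\left(Z,\Po(\lambda)\right)\leq\frac{(2c)^r}{r!}+2^r\delta.\]
\end{lemma}

\begin{proof}
We have $\mu(Z\geq r)\leq\E\binom Zr$. For $0\leq i<r$, the Bonferroni inequalities give
\[\left|\mu(Z=i)-\sum_{s=i}^{r-1}(-1)^{s-i}\binom si\E\binom Zs\right|\leq\binom ri\E\binom Zr.\]
The same bounds hold for $\Po(\lambda)$, whose binomial moments are $\lambda^s/s!$. Summing over $i$ shows that the $\ell^1$ distance between the two laws is at most $2^r\delta+2^r(2c^r/r!+\delta)$.
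\end{proof}

\section{A Shearer-type inequality for almost commuting subgroups}\label{sec:shearer}

Given subgroups $K_1,\ldots,K_n$ of $X$ and $I\subseteq[n]$, let $K_I$ be the group generated by the $K_a$ with $a\in I$. In this section we abbreviate $P_{K_I}$ to $P_I$, and $P_{K_a}$ to $P_a$.

\begin{definition}
The subgroups $K_1,\ldots,K_n$ form a \emph{$\theta$-system} if they generate $X$ and
\[\|P_aP_b-P_{\{a,b\}}\|\leq\theta\quad\text{for all }a\neq b.\]
\end{definition}

The next lemma is a version of the angle criterion of \cite{DJ,EJ,Kassabov}.

\begin{lemma}\label{lem:product}
In a $\theta$-system with $\theta\leq1/(2n)$, all $I,I'\subseteq[n]$ satisfy
\[\|P_IP_{I'}-P_{I\cup I'}\|\leq24n^2\theta.\]
\end{lemma}

\begin{proof}
Put $\Delta_a=1-P_a$ and $\Delta_I=\sum_{a\in I}\Delta_a$. Two orthogonal projections split into common blocks of dimension at most two. On a one-dimensional block, $\Delta_a+\Delta_b$ is $0$, $1$ or $2$. On an irreducible two-dimensional block, its eigenvalues are $1\pm\theta'$ with $0\leq\theta'\leq\theta$. Thus $(\Delta_a+\Delta_b)^2\geq(1-\theta)(\Delta_a+\Delta_b)$, that is,
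\[\Delta_a\Delta_b+\Delta_b\Delta_a\geq-\theta(\Delta_a+\Delta_b).\]
Summing over pairs gives $\Delta_I^2\geq(1-n\theta)\Delta_I\geq\Delta_I/2$. The kernel of $\Delta_I$ is the range of $P_I$, so $\|(1-P_I)f\|_2\leq2\|\Delta_If\|_2$ for every $f$.

Let $\Pi$ be a product of at most $2n$ factors $P_a$, in which exactly the indices in $I$ occur. Each commutator $P_aP_b-P_bP_a$ has norm at most $2\theta$. Moving $\Delta_a$ to the right until it meets $P_a$, we get $\|\Delta_a\Pi\|\leq4n\theta$ for $a\in I$. Since $P_I\Pi=P_I$, this yields $\|\Pi-P_I\|\leq8n^2\theta$. Apply this bound to a product for $I$, a product for $I'$, and their concatenation.
\end{proof}

Shearer's inequality \cite{CGFS} implies that a function of moderate size on a product space has nearly constant conditional expectation on most members of a thin family of coordinate sets. We need the analogue for $\theta$-systems. Related sampling results for high dimensional expanders appear in \cite{DH}.

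\begin{theorem}\label{thm:shearer}
Consider a $\theta$-system with $\theta\leq1/(2n)$. Let $F_1,\ldots,F_k\subseteq[n]$, with each index lying in at most $r$ of these sets. If $f:X\to\mathbb R$ satisfies $\|f\|_1\leq1$ and $\|f\|_2^2\leq B$, where $B\geq2$, then
\[\frac1k\sum_{j=1}^k\left\|P_{[n]\setminus F_j}f-\E f\right\|_1\leq C\sqrt{\frac{r\log B}{k}+n^3\theta B}.\]
\end{theorem}

\begin{proof}
Let $f_+$ and $f_-$ be the positive and negative parts of $f$. By linearity it suffices to treat the two functions $u=1+(f_\pm-\E f_\pm)/2$. They satisfy $u\geq1/2$, $\E u=1$ and $\|u\|_2^2\leq B$. For $F\subseteq[n]$, define
\[u_F=P_{[n]\setminus F}\,u,\qquad\mathcal D(F)=\E(u_F\log u_F).\]
Then $\mathcal D(\emptyset)=0$. By Jensen's inequality, $\mathcal D$ is increasing and $\mathcal D([n])\leq\log B$.

We claim that $\mathcal D$ is almost supermodular:
\begin{equation}\label{eq:super}
\mathcal D(F)+\mathcal D(F')-\mathcal D(F\cap F')-\mathcal D(F\cup F')\leq48n^2\theta B.
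\end{equation}
Put $w=u_Fu_{F'}/u_{F\cap F'}$. The left side of (\ref{eq:super}) equals $\E\big(u_{F\cup F'}\log(w/u_{F\cup F'})\big)$, which is at most $\log\E w$ by Jensen's inequality. Let $I$ and $I'$ be the complements of $F$ and $F'$, and put
\[\varphi=\frac{u_F}{\sqrt{u_{F\cap F'}}},\qquad\varphi'=\frac{u_{F'}}{\sqrt{u_{F\cap F'}}}.\]
Then $P_I\varphi=\varphi$ and $P_{I'}\varphi'=\varphi'$, while $P_{I\cup I'}$ maps both functions to $\sqrt{u_{F\cap F'}}$. Both have squared norm at most $2B$. By Lemma \ref{lem:product},
\[\E w=\langle\varphi,P_IP_{I'}\varphi'\rangle\leq\E u_{F\cap F'}+48n^2\theta B=1+48n^2\theta B.\]
This proves (\ref{eq:super}).

For $a\in F_j$, apply (\ref{eq:super}) with $F=F_j\cap[a]$ and $F'=[a-1]$. We obtain
\[\mathcal D(F_j\cap[a])-\mathcal D(F_j\cap[a-1])\leq\mathcal D([a])-\mathcal D([a-1])+48n^2\theta B.\]
Summing over $a\in F_j$ and over $j$ gives $\sum_j\mathcal D(F_j)\leq r\log B+48kn^3\theta B$. We conclude by Pinsker's inequality $\|u_F-1\|_1^2\leq2\mathcal D(F)$ and the Cauchy--Schwarz inequality.
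\end{proof}

\section{Two systems of subgroups in special linear groups}\label{sec:groups}

Let $n=n_1n_2$ with $n_1\geq4$ and $n_2\geq5$. Let $\F_p\subseteq\F_Q\subseteq\F$ be finite fields of characteristic $2$, so that $p$ and $Q$ are powers of $2$. Choose $\zeta\neq0$ with $\F=\F_2[\zeta]$. In this section $X=\SL_n(\F)$, and $\equiv$ means congruence modulo $n_1$.

We arrange the coordinates on the cycle $\mathbb Z/n\mathbb Z$, whose \emph{edge} $a$ goes from $a$ to $a+1$. In terms of the matrix units $E_{ab}$, put
\[e_a=E_{a,a+1}\quad(1\leq a<n),\qquad e_n=\zeta E_{n,1},\qquad\hat e_a=\sum_{b\equiv a}e_b.\]
We define a fine and a coarse family of abelian subgroups by
\[R_a=1+\F_Qe_a\quad(a\in[n]),\qquad K_a=1+\F_pe_a+\F_p\hat e_a\quad(a\in[n_1]).\]
The first family is of the kind used in \cite{KO}. The second is designed so that its proper subfamilies generate groups whose order is bounded independently of $n_2$ and $Q$.

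We will use that matrices $u,u'$ with $u^2=u'^2=u'u=0$ satisfy
\begin{equation}\label{eq:comm}
(1+u)(1+u')(1+u)^{-1}(1+u')^{-1}=1+uu'.
\end{equation}

\begin{lemma}\label{lem:systems}
The groups $K_a$ form a $p^{-1/2}$-system, and the groups $R_a$ form a $Q^{-1/2}$-system.
\end{lemma}

\begin{proof}
Let $X'$ be generated by the $K_a$. It contains every $1+\hat e_b$ and, by (\ref{eq:comm}), every $1+\hat e_b\hat e_{b+1}$. Fix $a\in[n_1]$ and put $w_s=e_ae_{a+1}\cdots e_{a+s-1}$, a nonzero multiple of $E_{a,a+s}$. We claim that $1+w_s\in X'$ whenever $s\not\equiv0$. This holds for $s=1$. If it holds for $s$ and $s+1\not\equiv0$, then (\ref{eq:comm}) with $u=w_s$ and $u'=\hat e_{a+s}$ gives it for $s+1$. If $s+1\equiv0$, then $u'=\hat e_{a+s}\hat e_{a+s+1}$ gives it for $s+2$.

Since $w_{s+n}=\zeta w_s$, it follows that $1+\F E_{ab}\subseteq X'$ when $a\in[n_1]$ and $b\not\equiv a$. Extending the products to the left instead gives the same inclusion when $b-1\in[n_1]$ and $a\not\equiv b$. For arbitrary $a\neq b$, choose $a'\in\{2,3,4\}$ congruent to neither, and apply (\ref{eq:comm}) to multiples of $E_{aa'}$ and $E_{a'b}$. Thus $X'$ contains all elementary matrices, and $X'=X$. Each $K_a$ lies in a product of groups $R_b$, so the $R_b$ generate $X$ too.

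For the norm bound we follow \cite{EJ}. Two groups $K_a$ commute unless their indices are cyclically consecutive, and commuting groups satisfy the bound with $\theta=0$. Consecutive groups have the form $K=1+\mathfrak a$ and $K'=1+\mathfrak b$, for $\F_p$-spaces with $\mathfrak{aa}=\mathfrak{bb}=\mathfrak{ba}=0$. The elements $1+uu'$ with $u\in\mathfrak a$ and $u'\in\mathfrak b$ are central in $\langle K,K'\rangle$. In an irreducible complex representation of this group, they act by scalars $\chi(1+uu')$.

If all these scalars are $1$, then $K$ and $K'$ commute in the representation, and $P_KP_{K'}=P_{\langle K,K'\rangle}$ there. Otherwise there are no invariant vectors, and
\[\mathfrak a_0=\{u\in\mathfrak a:\chi(1+uu')=1\text{ for all }u'\in\mathfrak b\}\]
is a proper $\F_p$-subspace of $\mathfrak a$. By (\ref{eq:comm}), multiplying $P_{K'}\pi(1+u)P_{K'}$ by any $\chi(1+uu')$ does not change it. So this operator vanishes for $u\notin\mathfrak a_0$, and $\|P_KP_{K'}\|^2=\|P_{K'}P_KP_{K'}\|\leq1/p$. The argument for the $R_a$ is identical, with $Q$ in place of $p$.
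\end{proof}

Put $e_a^-=E_{a+1,a}$ for $a<n$, and $e_n^-=\zeta^{-1}E_{1,n}$. For a path $I$ in the cycle, let $\SL(I)$ be generated by the groups $1+\F_Qe_a$ and $1+\F_Qe_a^-$, where $a$ ranges over the edges of $I$.

For $b\in[n]$, let $\delta_b$ be the diagonal matrix whose first $b$ entries are $1$ and whose other entries are $\zeta$. Then
\begin{equation}\label{eq:gauge}
\delta_b^{-1}e_a\delta_b=E_{a,a+1},\qquad\delta_b^{-1}e_a^-\delta_b=E_{a+1,a}\qquad\text{for all }a\neq b.
\end{equation}
Hence $\SL(I)$ is conjugate to the special linear group over $\F_Q$ on the vertices of $I$.

For $a\in[n_1]$, let $M_a$ be generated by the $K_b$ with $b\neq a$. For $l\in\mathcal L:=\{2,\ldots,n_2-2\}$, put
\[W_l=\{ln_1+1,\ldots,ln_1+n_1\},\qquad G_l=\SL(I_l),\]
where $I_l$ is the path formed by the edges outside $W_l$. The sets $W_l$ are disjoint, and $G_l$ contains $R_b$ for all $b\notin W_l$. Finally, define
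\[T_{l,y}=\E_{g\in G_l}\,\pi(gyg^{-1}).\]

\begin{lemma}\label{lem:subgroups}
Let $a\in[n_1]$ and $l\in\mathcal L$.
\begin{enumerate}[(i)]
\item We have $|M_a|\leq p^{2n_1^2}$ and $|\langle G_l,M_a\rangle|\leq Q^{n^2}$.
\item For $y\in M_a\setminus\{1\}$ and every function $f$,
\[\|T_{l,y}f\|_2\leq\|P_{G_l}f\|_2+CQ^{-1/4}\|f\|_2.\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Neither $G_l$ nor $M_a$ uses the edge $b=ln_1+a$. By (\ref{eq:gauge}), conjugation by $\delta_b$ takes both groups into $\SL_n(\F_Q)$. This gives the second bound.

Deleting the edges congruent to $a$ cuts the cycle into $n_2$ paths with $n_1$ vertices each, which we call blocks. A block is \emph{special} if it contains an edge in $[n_1]$, and \emph{ordinary} otherwise. At most two blocks are special. After the conjugation, every element of $M_a$ is block diagonal with unitriangular blocks over $\F_p$, and all its ordinary blocks are equal. Indeed, this is true of the generators. Therefore $|M_a|\leq p^{3n_1(n_1-1)/2}$.

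(ii) Remove the two blocks containing the vertices $b$ and $b+1$, and let $I$ be the remaining path. It has no edge in $W_l$, so $H=\SL(I)$ lies in $G_l$. As $2\leq l\leq n_2-2$, the removed blocks are ordinary. As $n_2\geq5$, the path $I$ contains an ordinary block besides all special ones. Consequently $y=y'y''$, where $y'\in H$ is unipotent and different from $1$, and $y''$ commutes with $H$. By Lemma \ref{lem:gluck}, the operator $T=\E_{g\in H}\,\pi(gyg^{-1})$ satisfies
\begin{equation}\label{eq:T}
\|Tf\|_2\leq\|P_Hf\|_2+CQ^{-1/2}\|f\|_2.
\end{equation}

Suppose that $P_{G_l}f=0$. The path $I$ has fewer vertices than $I_l$, so no element of $H\setminus\{1\}$ is central in $G_l$. Lemma \ref{lem:gluck}, now applied to $G_l$, gives
\[\E_{g\in G_l}\|P_H\pi(g^{-1})f\|_2^2=\E_{u\in H}\langle f,T_{l,u}f\rangle\leq\left(|H|^{-1}+CQ^{-1/2}\right)\|f\|_2^2.\]
Since $T_{l,y}=\E_{g\in G_l}\pi(g)T\pi(g^{-1})$, we deduce from (\ref{eq:T}) that $\|T_{l,y}f\|_2\leq CQ^{-1/4}\|f\|_2$. For general $f$, apply this to $f-P_{G_l}f$ and use $\|T_{l,y}\|\leq1$.
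\end{proof}

\section{A Poisson law on Cayley graphs}\label{sec:poisson}

Fix integers $v\geq1$ and $r\geq2$, and a real number $c\geq10$. We let $d\to\infty$ through multiples of $v$. The symbols $O(\cdot)$ and $o(1)$ may depend on $v$, $r$ and $c$. They never depend on the field $\F$ or on the sets under consideration.

\subsection{The generators}

Put
\[L=\log d,\quad k=\lfloor L^{1/(3r)}\rfloor,\quad q=\lceil L^2\rceil,\quad\ell=vq,\quad m=\left\lfloor\frac{d}{2\ell k^2q^2}\right\rfloor.\]
We use the group $X=\SL_n(\F)$ of Section \ref{sec:groups} with $n_1=\binom kr$, $n_2=\ell+3$ and $p=2^k$, and we take for $Q$ the least power of $p$ with $Q\geq d^4$. Then $p$ exceeds every fixed power of $L$, and Lemma \ref{lem:subgroups}(i) gives
\begin{equation}\label{eq:sizes}
n=O(L^{7/3}),\qquad|M_a|=d^{o(1)},\qquad\log|\langle G_l,M_a\rangle|=O(L^6).
\end{equation}
Split $\mathcal L$ into classes $\mathcal L_1,\ldots,\mathcal L_v$ of size $q$.

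List the $r$-element subsets of $[k]$ as $J_1,\ldots,J_{n_1}$, and define
\[H_j=\langle K_a:j\notin J_a\rangle\qquad(j\in[k]).\]
Thus $|H_j|\geq p$, and $H_j\leq M_a$ whenever $j\in J_a$. In particular, any $r$ of the groups $H_j$ lie in a common $M_a$.

Apply Theorem \ref{thm:shearer} to the coarse system, with $F_j=\{a:j\in J_a\}$. We get
\begin{equation}\label{eq:S1}
\E_j\|P_{H_j}f-\E f\|_1=o(1)\quad\text{if }\|f\|_1=O(1)\text{ and }\|f\|_2\leq L^{O(1)}.
\end{equation}
Next apply it to the fine system, with the disjoint sets $W_l$, $l\in\mathcal L_i$. Since $G_l$ contains $R_b$ for $b\notin W_l$, we get
\begin{equation}\label{eq:S2}
\E_{l\in\mathcal L_i}\|P_{G_l}f-\E f\|_1=o(1)\quad\text{if }\|f\|_1=O(1)\text{ and }\|f\|_2^2=O(d).
\end{equation}

For each $l\in\mathcal L$, take a set $\Omega_l$ of $2m$ \emph{labels}, arranged in pairs $\{\omega,\bar\omega\}$. Let $\Omega$ be the disjoint union of these sets. A label in $\Omega_l$ has \emph{color} $i$ if $l\in\mathcal L_i$. Put $\Sigma=[k]\times[q]$, and call the first coordinate of $\sigma\in\Sigma$ its \emph{type}. We make the following independent uniform choices.
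\begin{itemize}
\item For each pair $\{\omega,\bar\omega\}\subseteq\Omega_l$, choose $g_\omega\in G_l$, and put $g_{\bar\omega}=g_\omega^{-1}$.
\item For each $\omega\in\Omega$ and each $\sigma\in\Sigma$ of type $j$, choose $h_{\omega\sigma}\in H_j$.
\end{itemize}
The generators are
\begin{equation}\label{eq:gens}
s_{\omega\sigma\sigma'}=h_{\bar\omega\sigma}^{-1}\,g_\omega\,h_{\omega\sigma'}\qquad(\omega\in\Omega,\ \sigma,\sigma'\in\Sigma).
\end{equation}
For now we regard them as a list, with repetitions allowed. Its length $d'=2m\ell k^2q^2$ satisfies $(1-o(1))d\leq d'\leq d$. The entries of each color form a symmetric list, because $s_{\omega\sigma\sigma'}^{-1}=s_{\bar\omega\sigma'\sigma}$.

\subsection{Two properties of the random choices}

Let $\mathcal M=\bigcup_aM_a\setminus\{1\}$ and $\tau=L^4/\sqrt m$. Then $|\mathcal M|=d^{o(1)}$ and $\tau^2\leq L^{O(1)}/d$.

\begin{lemma}\label{lem:operators}
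With probability $1-o(1)$, the following hold for all $l\in\mathcal L$, all $y\in\mathcal M$, and all $\sigma,\sigma'\in\Sigma$, whose types we denote by $j,j'$:
\begin{align}
\left\|\E_{\omega\in\Omega_l}\pi(g_\omega h_{\omega\sigma})-P_{G_l}P_{H_j}\right\|&\leq\tau,\label{eq:O1}\\
\left\|\E_{\omega\in\Omega_l}\pi(h_{\omega\sigma}^{-1}h_{\omega\sigma'})-P_{H_j}P_{H_{j'}}\right\|&\leq\tau\quad\text{if }\sigma\neq\sigma',\label{eq:O2}\\
\left\|\E_{\omega\in\Omega_l}\pi(g_\omega yg_\omega^{-1})-T_{l,y}\right\|&\leq\tau,\label{eq:O3}\\
\left\|\E_{\omega\in\Omega_l}\pi(s_{\omega\sigma\sigma'})-P_{H_j}P_{G_l}P_{H_{j'}}\right\|&\leq\tau.\label{eq:O4}
\end{align}
\end{lemma}

\begin{proof}
After grouping $\omega$ with $\bar\omega$, each line compares an average of $m$ independent operators with its expectation. The group elements involved lie in a single group $\langle G_l,M_a\rangle$. By Lemma \ref{lem:tropp} and (\ref{eq:sizes}), each estimate fails with probability at most $\exp(O(L^6)-L^8/32)$. There are only $d^{o(1)}$ estimates.
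\end{proof}

The second property is the union bound inside a bounded piece. For $\mathcal B\subseteq X\times\Omega$ and $j\in[k]$, define
\begin{align*}
U_j(\mathcal B)&=\{zh_{\omega\sigma}:(z,\omega)\in\mathcal B,\ \sigma\text{ of type }j\},\\
w_j(\mathcal B;x)&=|\{(z,\omega)\in\mathcal B:z\in xH_j\}|,\\
u_j(\mathcal B;x)&=1-\left(1-|H_j|^{-1}\right)^{qw_j(\mathcal B;x)}.
\end{align*}
Call $\mathcal B\subseteq M_a\times\Omega$ \emph{admissible} if its elements have distinct labels and $|\mathcal B|\leq c|M_a|/(kq)$.

\begin{lemma}\label{lem:local}
With probability $1-o(1)$, for all $a\in[n_1]$, all nonempty $J\subseteq J_a$ and all admissible sets $\mathcal B_j\subseteq M_a\times\Omega$, $j\in J$, we have
\begin{equation}\label{eq:local}
\Bigg|\,\Big|\bigcap_{j\in J}U_j(\mathcal B_j)\Big|-\sum_{x\in M_a}\prod_{j\in J}u_j(\mathcal B_j;x)\Bigg|\leq L^{-2/5}|M_a|.
\end{equation}
\end{lemma}

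\begin{proof}
Fix $a$, $J$ and the sets $\mathcal B_j$. Labels are distinct within each $\mathcal B_j$, and different values of $j$ use different indices $\sigma$. Hence the points $zh_{\omega\sigma}$ involved are independent, and each is uniform in its coset $zH_j\subseteq M_a$. The sum in (\ref{eq:local}) is therefore the expected size of the intersection.

There are at most $rc|M_a|/k$ points, and moving one changes the size of the intersection by at most $1$. By Lemma \ref{lem:mcd}, the estimate (\ref{eq:local}) fails with probability at most
\[2\exp\left(-\frac{2k|M_a|}{rcL^{4/5}}\right).\]
The number of choices for the sets $\mathcal B_j$ is at most
\[\left(1+|M_a||\Omega|\right)^{rc|M_a|/(kq)}=\exp\left(O\left(\frac{|M_a|}{kL}\right)\right).\]
As $|M_a|\geq p$, the total failure probability is at most $2^{r+1}n_1\exp(-pL^{-4/5})=o(1)$.
\end{proof}

From now on we fix a choice satisfying both lemmas.

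\subsection{Sets of critical size}

Given $A_1,\ldots,A_v\subseteq X$, write $A_\omega=A_i$ when $\omega$ has color $i$, and put
\[\alpha=\frac1v\sum_{i=1}^v\mu(A_i),\qquad\lambda=d\alpha,\qquad D'(x)=|\{(\omega,\sigma,\sigma'):x\in A_\omega s_{\omega\sigma\sigma'}\}|.\]
The mean of $D'$ is $\lambda'=d'\alpha\leq\lambda$.

\begin{proposition}\label{prop:critical}
If $1/c\leq\lambda\leq c$, then $\dtv(D',\Po(\lambda))\leq(2c)^r/r!+o(1)$.
\end{proposition}

\begin{proof}
A \emph{star} is a triple $(x,\omega,\sigma)$ with $x\in A_\omega$. Its \emph{center} is $z=xh_{\bar\omega\sigma}^{-1}g_\omega$, and it contributes to $D'$ at the points $zh_{\omega\sigma'}$, $\sigma'\in\Sigma$. The number of stars is $\rho|X|$, where $\rho=\lambda'/(kq)$.

\medskip
\textbf{Step 1. The centers are evenly spread over the cosets of most $H_j$.}
For $l\in\mathcal L_i$, put
\[f_l=\alpha^{-1}\one_{A_i},\qquad\Phi_l=\E_{\omega\in\Omega_l}\E_{\sigma}\,\pi(g_\omega h_{\omega\sigma})f_l,\qquad\Phi=\E_l\Phi_l.\]
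Since $g_\omega^{-1}=g_{\bar\omega}$, the number of stars with center $z$ and label in $\Omega_l$ is $\rho\Phi_l(z)/\ell$. So $\rho\Phi(z)$ counts all stars with center $z$.

Let $\bar P=\E_jP_{H_j}$, and decompose
\begin{equation}\label{eq:decomp}
\Phi_l=\E f_l+\psi_l+\xi_l,\qquad\psi_l=P_{G_l}\bar Pf_l-\E f_l,\qquad\xi_l=\Phi_l-P_{G_l}\bar Pf_l.
\end{equation}
We have $\|f_l\|_1\leq v$ and $\|f_l\|_2^2\leq vcd$, and $f_l$ depends only on the class of $l$. Thus (\ref{eq:S2}) and (\ref{eq:O1}) give
\begin{equation}\label{eq:errors}
\E_l\|\psi_l\|_1=o(1),\qquad\|\xi_l\|_2\leq\tau\|f_l\|_2\leq L^{O(1)}.
\end{equation}
Also $\E\xi_l=0$ and $\|\xi_l\|_1\leq2v$, so (\ref{eq:S1}) applies to $\E_l\xi_l$. The numbers $\E f_l$ have average $1$. We conclude that
\begin{equation}\label{eq:even}
\E_j\|P_{H_j}\Phi-1\|_1=o(1).
\end{equation}

\textbf{Step 2. Few stars share both center and label with another star.}
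Put $A=\bigcup_iA_i$, so that $\alpha\leq\mu(A)\leq v\alpha$. Let $\gamma=L^{-3}$ and $Y_j=\{P_{H_j}\one_A>\gamma\}$. The set $Y_j$ is a union of cosets $xH_j$, and $\mu(Y_j)\leq\mu(A)/\gamma$. We claim that
\begin{equation}\label{eq:Yj}
\E_j\,\mu(A\cap Y_j)=o(\alpha).
\end{equation}

The set $A$ is too small for (\ref{eq:S1}), so we use translates of it. Let $\nu=\lceil\gamma^2/\mu(A)\rceil$. For $x_1,\ldots,x_\nu\in X$, put
\[\tilde f=\frac1{\nu\mu(A)}\sum_{i=1}^\nu\one_{x_iA},\qquad\tilde Y_j=\bigcup_{i=1}^\nu x_iY_j.\]
For independent uniform $x_i$, the expectation of $\|\tilde f\|_2^2$ is at most $1+\gamma^{-2}$. Fix a choice that meets this bound. The set $\tilde Y_j$ is again a union of cosets $xH_j$, and $\mu(\tilde Y_j)\leq2\gamma$. Hence
\[\frac{\mu(A\cap Y_j)}{\mu(A)}\leq\langle\tilde f,\one_{\tilde Y_j}\rangle=\langle P_{H_j}\tilde f,\one_{\tilde Y_j}\rangle\leq2\gamma+\|P_{H_j}\tilde f-1\|_1,\]
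and (\ref{eq:Yj}) follows from (\ref{eq:S1}).

Suppose that $(x,\omega,\sigma)$ shares its center and label with another star. Then $xh_{\bar\omega\sigma}^{-1}h_{\bar\omega\sigma'}\in A$ for some $\sigma'\neq\sigma$. Let $j$ be the type of $\sigma$. By (\ref{eq:Yj}), the stars with $x\in Y_j$ form a fraction $o(1)$ of all stars. Since $P_{H_j}\one_{A\setminus Y_j}\leq\gamma$ everywhere, (\ref{eq:O2}) bounds the fraction of the remaining ones by
\[\frac1\alpha\,\E_\sigma\sum_{\sigma'\neq\sigma}\E_\omega\left\langle\one_{A\setminus Y_j},\pi(h_{\omega\sigma}^{-1}h_{\omega\sigma'})\one_A\right\rangle\leq vkq(\gamma+\tau)=o(1).\]

\textbf{Step 3. Labels rarely repeat within a coset of any $M_a$.}
Call a star with center $z$ \emph{bad} if another star with the same label has its center in $\bigcup_azM_a$. We show that a fraction $o(1)$ of the stars is bad. By Step 2, we need only consider the case where the other center is $zy$ with $y\in\mathcal M$.

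Put $A'=\bigcup_jAH_j$ and $Y_l'=\{P_{G_l}\one_{A'}>d^{-1/2}\}$. By (\ref{eq:sizes}), we have $\mu(A')=\alpha d^{o(1)}$, and hence $\mu(Y_l')\leq d^{-1/2+o(1)}$. For a star $(x,\omega,\sigma)$ with $\omega\in\Omega_l$, the point $x'=xh_{\bar\omega\sigma}^{-1}$ lies in $A'$. It lies in $Y_l'$ exactly when the center $x'g_\omega$ does. By (\ref{eq:decomp}) and (\ref{eq:errors}), the fraction of stars for which this happens is
\[\E_l\langle\Phi_l,\one_{Y_l'}\rangle\leq\E_l\left(v\mu(Y_l')+\|\psi_l\|_1+\|\xi_l\|_2\,\mu(Y_l')^{1/2}\right)=o(1).\]

For every other star under consideration, we have $x'\in A_l':=A'\setminus Y_l'$ and $x'g_\omega yg_\omega^{-1}\in A'$ for some $y\in\mathcal M$. For fixed $\omega$ and $\sigma$, the map $x\mapsto x'$ is injective. So the fraction of these stars is at most
\begin{equation}\label{eq:bad}
\frac1\alpha\sum_{y\in\mathcal M}\E_l\,\E_{\omega\in\Omega_l}\left\langle\one_{A_l'},\pi(g_\omega yg_\omega^{-1})\one_{A'}\right\rangle.
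\end{equation}
Note that $\|P_{G_l}\one_{A_l'}\|_2^2\leq d^{-1/2}\mu(A')$, and that the adjoint of $T_{l,y}$ is $T_{l,y^{-1}}$. By (\ref{eq:O3}) and Lemma \ref{lem:subgroups}(ii), the quantity (\ref{eq:bad}) is at most
\[\frac{|\mathcal M|\,\mu(A')}{\alpha}\left(d^{-1/4}+CQ^{-1/4}+\tau\right)=d^{-1/4+o(1)}.\]

\textbf{Step 4. The moments.}
For each $j$, discard the bad stars. Then discard as few further stars as possible, so that each coset $xH_j$ contains at most $\rho|H_j|$ centers, counted with multiplicity. Let $\mathcal B_j$ be the set of pairs (center, label) of the stars that remain. Distinct remaining stars give distinct pairs.

At the start, $xH_j$ contains $\rho|H_j|P_{H_j}\Phi(x)$ centers. So the second stage removes at most $\rho|X|\,\|P_{H_j}\Phi-1\|_1+|X|/|H_j|$ stars. Since $1/|H_j|\leq1/p=o(\rho)$, Step 3 and (\ref{eq:even}) give
\begin{equation}\label{eq:kept}
\E_j|\mathcal B_j|=(1-o(1))\rho|X|.
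\end{equation}

Write $U_j=U_j(\mathcal B_j)$, $u_j=u_j(\mathcal B_j;\cdot)$ and $\lambda_j=qw_j(\mathcal B_j;\cdot)/|H_j|$. Pointwise, we have
\[0\leq\lambda_j\leq\lambda'/k,\qquad\lambda_j-\lambda_j^2\leq u_j\leq\lambda_j.\]
By (\ref{eq:kept}), the mean of $\sum_j\lambda_j$ is $\lambda-o(1)$. Thus $\sum_ju_j$ is at most $\lambda$ everywhere and has mean $\lambda-o(1)$, so it is within $o(1)$ of $\lambda$ in $L^1$. As $u_j\leq c/k$, it follows for $1\leq s\leq r$ that
\begin{equation}\label{eq:symmetric}
\E\sum_{|J|=s}\prod_{j\in J}u_j=\frac1{s!}\,\E\Big(\sum_ju_j\Big)^s+O(1/k)=\frac{\lambda^s}{s!}+o(1).
\end{equation}

Given a nonempty $J$ with $|J|\leq r$, choose $a$ with $J\subseteq J_a$. For $j\in J$, consider the part of $\mathcal B_j$ with centers in a coset $xM_a$. Its labels are distinct, because bad stars were discarded, and its size is at most $\rho|M_a|$. After left translation by $x^{-1}$ it is therefore admissible. Summing (\ref{eq:local}) over all cosets of $M_a$ gives
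\[\Big|\mu\Big(\bigcap_{j\in J}U_j\Big)-\E\prod_{j\in J}u_j\Big|\leq L^{-2/5}.\]
There are at most $k^r\leq L^{1/3}$ sets $J$ of each size. By (\ref{eq:symmetric}), the function $Z=\sum_j\one_{U_j}$ satisfies
\[\E\binom Zs=\sum_{|J|=s}\mu\Big(\bigcap_{j\in J}U_j\Big)=\frac{\lambda^s}{s!}+o(1)\qquad(1\leq s\leq r).\]
Finally, $Z\leq D'$ and $\E D'\leq\lambda=\E Z+o(1)$. Both functions are integer valued, so $\mu(Z\neq D')=o(1)$. Lemma \ref{lem:moments} completes the proof.
\end{proof}

\subsection{Sets of arbitrary size}

\begin{proof}[Proof of Theorem \ref{thm:Main2}]
Let $c$ be large in terms of $v$ and $\eps$. Choose $r$ with $(2c)^r/r!\leq c^{-2}/2$. For large $d$, Proposition \ref{prop:critical} gives
\begin{equation}\label{eq:window}
\dtv(D',\Po(\lambda))\leq c^{-2}\quad\text{whenever }1/c\leq\lambda\leq c.
\end{equation}
Pulling sets back from a quotient group preserves densities and the law of $D'$. So (\ref{eq:window}) holds for the image of the list (\ref{eq:gens}) in $\PSL_n(\F)$. From now on, $X$ denotes this quotient.

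Suppose that $0<\lambda<1/c$, and put $\nu=\lceil2/(c\lambda)\rceil$, so that $2/c\leq\nu\lambda\leq3/c$. For independent uniform $x_1,\ldots,x_\nu\in X$, the set $\tilde A_i=\bigcup_jx_jA_i$ has expected measure at least $\nu\mu(A_i)(1-\nu\mu(A_i))$. Here $\nu\mu(A_i)\leq3v/(cd)\leq1/c$. For some choice of the $x_j$, the parameter $\tilde\lambda$ of the sets $\tilde A_i$ therefore lies between $(1-1/c)\nu\lambda$ and $\nu\lambda$. The support of their counting function is a union of $\nu$ translates of the support of $D'$. Applying (\ref{eq:window}) to these sets, we obtain
\[\nu\,\mu(D'\geq1)\geq1-e^{-\tilde\lambda}-c^{-2}\geq(1-3/c)\,\nu\lambda.\]
Together with $\E D'\leq\lambda$, this gives
\begin{equation}\label{eq:small}
(1-3/c)\lambda\leq\mu(D'\geq1)\leq\lambda,\qquad\mu(D'\geq2)\leq3\lambda/c.
\end{equation}
We conclude that, for all $A_1,\ldots,A_v$,
\begin{equation}\label{eq:all}
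\dtv(D',\Po(\lambda))\leq C\lambda/c.
\end{equation}
Indeed, this follows from (\ref{eq:small}) when $\lambda<1/c$ and from (\ref{eq:window}) when $1/c\leq\lambda\leq c$, and it is trivial when $\lambda>c$.

We now turn the list into sets. Taking all $A_i=\{1\}$ in (\ref{eq:small}) shows that the list has at least $(1-3/c)d$ distinct entries. So at least $(1-6/c)d$ elements occur exactly once. We keep only these. Those of a given color form a symmetric set of size at most $d/v$. None of them is the identity or an involution, since such an entry occurs at least twice. Complete the set of color $i$ to a set $S_i$ of size $d/v$ by adding involutions $1+\kappa E_{12}$ with $\kappa\in\F_Q\setminus\{0\}$, all distinct.

At most $12d/c$ entries were deleted or added. Hence $\E|D-D'|\leq12v\lambda/c$, and (\ref{eq:poisson}) follows from (\ref{eq:all}).

It remains to bound the eigenvalues. By (\ref{eq:O4}), the average of $\pi$ over the list, acting on $\SL_n(\F)$, is within $\tau$ of $\bar P(\E_lP_{G_l})\bar P$. For $l\neq l'$, the complements of $W_l$ and $W_{l'}$ cover $[n]$. So Lemma \ref{lem:product} shows that $P_{G_l}P_{G_{l'}}$ has norm at most $24n^2Q^{-1/2}$ on functions of mean zero. On those functions,
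\[\|\E_lP_{G_l}\|^2\leq\frac1\ell+24n^2Q^{-1/2}=o(1).\]
Passing to the quotient does not increase this norm. Replacing the list by $\bigcup_iS_i$ changes the normalized operator by at most $12/c+o(1)$. All nontrivial eigenvalues therefore lie in $[-\eps,\eps]$.
\end{proof}

\begin{remark}\label{rem:explicit}
Treat $\zeta$ as an indeterminate. Then $G_l$ and $H_j$ become finite subgroups of $\SL_n(\F_Q[\zeta,\zeta^{-1}])$. By (\ref{eq:gauge}), each specialization of $\zeta$ is injective on every $\langle G_l,M_a\rangle$. Lemmas \ref{lem:operators} and \ref{lem:local} concern only these finite groups. One choice of the elements $g_\omega$ and $h_{\omega\sigma}$ thus works for all fields $\F$, and exhaustive search finds it in time independent of $\F$. A model of $\F$ can be constructed deterministically in time polynomial in $\log|\F|$ \cite{Shoup}. After that, listing the neighbors of a vertex takes a bounded number of field operations.
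\end{remark}

\section{Applications to vertex isoperimetry of Cayley graphs}\label{sec:applications}

\begin{proof}[Proof of Theorem \ref{thm:Main1}]
Apply Theorem \ref{thm:Main2} with $v=1$ and a small error $\eta$, and consider $C(X,S_1)$. For $A\subseteq X$ and $\lambda=d\mu(A)$, the set $\Gamma(A)$ is the support of $D$. Hence
\begin{equation}\label{eq:additive}
\left|\mu(\Gamma(A))-(1-e^{-\lambda})\right|\leq\eta\lambda\leq\eta(1+\lambda)(1-e^{-\lambda}).
\end{equation}
For $\lambda\leq\eta^{-1/2}$, the relative error is at most $2\sqrt\eta$. If $\lambda$ is larger, then $A$ has a subset whose parameter lies in $[\eta^{-1/2}-1,\eta^{-1/2}]$. Applying (\ref{eq:additive}) to this subset shows that $\mu(\Gamma(A))$ and $1-e^{-\lambda}$ both lie in $[1-C\sqrt\eta,1]$. For small enough $\eta$ we obtain (\ref{eq:profile}). The eigenvalue bound is part of Theorem \ref{thm:Main2}.
\end{proof}

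\begin{proof}[Proof of Corollary \ref{cor:hout}]
By Proposition \ref{prop:upper},
\[h^*_{Cay}(d)\leq h^*(d)\leq2^{d/(d+1)}-1=1-\frac{2\log2}{d}+O(d^{-2}).\]
For the lower bound, take the graphs of Theorem \ref{thm:Main1} with $\eps<1/8$. They are connected and non-bipartite by the eigenvalue bound. Let $A$ have measure $\alpha\in(0,1/2]$.

\textbf{Case 1.} $\alpha\leq1/4$. For large $d$, concavity gives $(1-\eps)(1-e^{-d\alpha})\geq2\alpha$. Therefore $|\Gamma(A)\setminus A|\geq|A|$.

\textbf{Case 2.} $1/4\leq\alpha\leq1/2$. Let $B=X\setminus(A\cup\Gamma(A))$ and $\beta=\mu(B)$. The set $\Gamma(B)$ is disjoint from $A$. So (\ref{eq:profile}) gives $1-e^{-d\beta}\leq1-\alpha+\eps$, that is, $\beta\leq-d^{-1}\log(\alpha-\eps)$. It follows that
\[\frac{|\Gamma(A)\setminus A|}{|A|}=\frac{1-\alpha-\beta}{\alpha}\geq\frac{1+d^{-1}\log(\alpha-\eps)}{\alpha}-1.\]
For large $d$, the right side decreases on $[1/4,1/2]$.

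Together the two cases give $h_{out}\geq1+2d^{-1}\log(1/2-\eps)$. Since $\eps$ is arbitrary, the corollary follows.
\end{proof}

\begin{remark}
Theorem \ref{thm:Main2} with $v=1$ determines other quantities for every nonempty set $A$. With $\lambda=d|A|/N$, the number of vertices with exactly one neighbor in $A$ is $(e^{-\lambda}\pm\eps)d|A|$. The random walk started uniformly in $A$ has, after one step, total variation distance
\[\E(1-D/\lambda)_+=e^{-\lambda}\frac{\lambda^{\lfloor\lambda\rfloor}}{\lfloor\lambda\rfloor!}\pm\eps\lambda\]
from the uniform distribution.
\end{remark}

\section{Extension to biregular bipartite graphs}\label{sec:extensions}

\begin{proof}[Proof of Theorem \ref{thm:Main3}]
Apply Theorem \ref{thm:Main2} with $v=ab$, $d=abd_0$ and a small error $\eta$. Index the resulting sets as $S_{ij}$, with $i\in[a]$ and $j\in[b]$. Put $V_1=X\times[a]$ and $V_2=X\times[b]$, and join $(x,i)\in V_1$ to $(xs,j)\in V_2$ for every $s\in S_{ij}$. The degrees are $bd_0$ and $ad_0$, and $X$ acts freely by left translation.

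Let $A\subseteq V_1$ have layers $A_1,\ldots,A_a\subseteq X$, and fix $j\in[b]$. The number of neighbors of $(x,j)$ in $A$ is $\sum_i|xS_{ij}\cap A_i|$. This is the function $D$ of Theorem \ref{thm:Main2}, with the empty set assigned to all colors $(i,j')$ with $j'\neq j$. Its mean is $\lambda=d_1|A|/|V_2|$, which does not depend on $j$. Averaging over $j$, we get
\[\left|\frac{|\Gamma(A)|}{|V_2|}-(1-e^{-\lambda})\right|\leq\eta\lambda.\]
The argument after (\ref{eq:additive}) turns this into a relative error of at most $C\sqrt\eta$ for every $A$. Since the sets $S_{ij}$ are symmetric, the same proof applies to subsets of $V_2$. The family is explicit by Remark \ref{rem:explicit}.
\end{proof}

\end{document}
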